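\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\title{Sinai diffusion of wavepackets \\ for Jacobi matrices with random hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Kk}{{\cal K}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\ce}{\chi_{\rm e}}
\newcommand{\co}{\chi_{\rm o}}
\newcommand{\hc}{\hat{\chi}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

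\begin{document}

\maketitle

\begin{abstract}
The long time spreading of a wavepacket is determined for Jacobi matrices with
random hopping terms and no potential, including the disordered
Su-Schrieffer-Heeger chain at its topological transition. The averaged $q$th
moment of the position grows like an explicit constant times $(\log T)^{2q-2}$
for $q>1$, like $\frac13\log\log T$ for $q=1$, and is bounded for $q<1$. The
tail of the wavepacket has a universal scaling form. The disorder may be weak
and its distribution singular. The proof shows that the strong disorder
renormalization group becomes exact at large distances. A second application
concerns the ground state of the random XX chain. It gives Fisher's inverse
square law for the longitudinal correlations, in summed form, and the
Refael-Moore law $\frac{\log 2}{3}\log L$ for the entanglement entropy.
\end{abstract}

\section{Introduction}

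Disorder traps a quantum particle on a line, and a basic question is how much
of this survives when the localization length diverges at a single energy. For
a random Jacobi matrix $H$ on $\ell^2(\ZZ)$, the answer is usually expressed
through the moments of the position operator $X$, averaged over time and
disorder:
\begin{equation}
\label{eq-moment}
M^q_T\;=\;\int_0^\infty\frac{2\,dt}{T}\;e^{-\frac{2t}{T}}\;
\EE\,\langle 0|\,e^{\imath Ht}\,|X|^q\,e^{-\imath Ht}\,|0\rangle\;,
\qquad q>0\;.
\end{equation}
Jitomirskaya and Schulz-Baldes \cite{JS} bounded these moments in two
situations. A uniformly positive Lyapunov exponent allows at most logarithmic
growth. In a random polymer model with a generic elliptic critical energy, one
has $M^q_T=T^{q-\frac12+o(1)}$ for $q>\frac12$, the lower bound coming from
\cite{JSS}.

\vspace{.2cm}

The oldest random Jacobi matrix, which goes back to Dyson \cite{Dys}, belongs
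to neither class. It has independent hopping terms $t_n$ and no potential. At
energy $0$ its transfer matrices are given by the exponential of a centered
random walk. They are unbounded, and yet the Lyapunov exponent vanishes. The
same happens in the disordered Su-Schrieffer-Heeger (SSH) chain at the
transition between its two topological phases \cite{MHSP}. Bagrets, Altland and
Kamenev \cite{BAK} predicted that propagation at such a transition takes place
on the length scale $(\log T)^2$, as for Sinai's walk \cite{Sin}. Here we prove
this for the chains just described and compute the constants. With $\sigma^2$
the variance of $\log t_n$, we obtain in particular
\begin{equation}
\label{eq-intro}
M^2_T\;\sim\;\frac{7}{90}\;\frac{(\log T)^2}{\sigma^2}\;,
\qquad
M^1_T\;\sim\;\frac13\;\log\log T\;.
\end{equation}
Theorems~\ref{theo-profile} and \ref{theo-moments} give the shape of the
wavepacket and all moments. They cover Bernoulli distributions, and for regular
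distributions they hold without the time average.

\vspace{.2cm}

The mechanism behind \eqref{eq-intro} is known in physics as the random singlet
phase. It comes from the strong disorder renormalization group of Ma, Dasgupta
and Hu \cite{MDH}, which Fisher \cite{Fis} solved and argued to be
asymptotically exact. In this picture a state of small energy lives on two
distant spots, namely a maximum and a minimum of the random walk
(see \cite{LMF} for the link with Sinai's walk and \cite{DMH} for predictions
on transport). Our main technical result, Proposition~\ref{prop-singlet},
justifies the picture for the matrix elements of bounded functions of $H$. It
therefore applies to the Fermi projection as well as to the propagator. This
leads to Theorem~\ref{theo-XX}, which proves the prediction of Refael and Moore
\cite{RM} for the entanglement entropy of the random XX chain. We know of no
earlier proof of that law.

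\vspace{.2cm}

Let us compare with the rigorous work on these models. The Dyson singularity of
the density of states was established in \cite{KV,DSS}, and localization away
from zero energy for chiral strips with regular disorder in \cite{Sha}. Bovier
and Faggionato \cite{BF} described the low lying eigenfunctions of the generator
of Sinai's walk by the extrema of the potential, and Lemma~\ref{lem-diagonal}
below is a statement of this kind. Fisher's description was confirmed for the
classical random field Ising chain in \cite{CGH}. The closest result is due to
Markovi\'c and Schulz-Baldes \cite{MS}. They consider a chain of $N$ sites at
times with $\log T$ of order $N^\alpha$, where $\alpha>\frac12$. They show that
the eigenfunction closest to zero energy has two localization centers, and
deduce a lower bound of order $(\log T)^{(q-1)/\alpha}$ on the moments. The
present results concern the infinite chain and include the upper bounds, the
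endpoint exponent and the constants.

\vspace{.2cm}

As in \cite{JS}, most of the work lies in the upper bound. One has to show that
the states of energy about $e^{-h}$ never carry the particle much further than
$h^2$, with constants independent of $h$. The estimate at fixed energy uses
negative moments of the transfer matrices in the manner of Le Page (see
\cite{BL,CKM}). To pass to all energies, we follow the familiar idea of testing
one box at energies determined by another \cite{DK,JZ}. In our version the test
energies are the zeros of a polynomial, and they are counted by Jensen's
formula. This requires no Wegner estimate and loses no power of $h$, which is
what makes exact constants accessible.

\vspace{.2cm}

Section~\ref{sec-results} states the results. Section~\ref{sec-walk} collects
the deterministic estimates and Section~\ref{sec-growth} the bounds at fixed
energy. Section~\ref{sec-upper} proves the upper bounds on the dynamics.
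Section~\ref{sec-singlet} identifies the scaling limit, and
Section~\ref{sec-proofs} derives the asymptotics from it. The facts needed about
Brownian motion are in the appendix.

\section{Models and results}
\label{sec-results}

We consider the Jacobi matrix on $\ell^2(\ZZ)$ given by
$$
H\,|n\rangle\;=\;t_{n+1}\,|n+1\rangle\;+\;t_n\,|n-1\rangle\;.
$$

\begin{defini}
\label{def-model}
$H$ is a critical random hopping model if the $t_n$ are independent, take values
in a compact subset of $(0,\infty)$, have a law depending only on the parity of
$n$, and
$$
\EE\,\log t_0\;=\;\EE\,\log t_1\;,
\qquad
\sigma^2\;=\;\tfrac12\,\bigl(\Var\log t_0+\Var\log t_1\bigr)\;>\;0\;.
$$
\end{defini}

This is assumed throughout. The main example is a non-constant i.i.d. sequence.
Two different laws give the SSH chain at its transition. Shifting or reflecting
the sequence $(t_n)$ preserves the definition. For a bounded Borel function $g$
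set
$$
p_g(n)\;=\;\frac12\,\sum_{m=0,1}\EE\,|\langle m+n|\,g(H)\,|m\rangle|^2\;.
$$
This is even in $n$, because $g(H)$ is a symmetric matrix. For
$g(E)=e^{-\imath tE}$ we write $p_t$, and we put
$$
\bar p_T\;=\;\int_0^\infty\frac{2\,dt}{T}\,e^{-\frac{2t}{T}}\,p_t\;,
\qquad
P_T(x)\;=\;\sum_{|n|>x}\bar p_T(n)\;,
\qquad
M^q_T\;=\;\sum_n|n|^q\,\bar p_T(n)\;.
$$
In the i.i.d. case the average over $m$ has no effect and $M^q_T$ is the
quantity \eqref{eq-moment}.

\vspace{.2cm}

The limits are expressed through the time $\tau$ at which a three-dimensional
Brownian motion started at the origin leaves the unit ball. It is classical that
$$
\EE\,e^{-\frac12k^2\tau}\;=\;\frac{k}{\sinh k}\;,
\qquad
\PP(\tau>y)\;=\;2\sum_{j\geq1}(-1)^{j+1}e^{-\frac12\pi^2j^2y}\;.
$$
In particular $\EE\,\tau=\frac13$ and $\EE\,\tau^2=\frac{7}{45}$. Define the
Sinai length and the scaling function by
$$
\ell_T\;=\;\frac{(\log T)^2}{\sigma^2}\;,
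\qquad
F(y)\;=\;\frac12\,\EE\,(\tau-y)_+
\;=\;\frac{2}{\pi^2}\sum_{j\geq1}\frac{(-1)^{j+1}}{j^2}\,e^{-\frac12\pi^2j^2y}\;.
$$
The main result describes the tail of the wavepacket at all times.

\begin{theo}
\label{theo-profile}
For every critical random hopping model,
$$
\lim_{x\to\infty}\;\sup_{T\geq2}\;
\bigl|\,x\,P_T(x)\,-\,F(x/\ell_T)\,\bigr|\;=\;0\;.
$$
If $t_0$ and $t_1$ have densities of bounded variation, the same holds without
time average, that is, with $p_T$ in place of $\bar p_T$.
\end{theo}

Since $F(0)=\frac16$, the probability to be further away than $x$ is
asymptotic to $\frac{1}{6x}$ for $1\ll x\ll\ell_T$, whatever the disorder. This
tail is cut off at the Sinai length.

\begin{theo}
\label{theo-moments}
The moments $M^q_T$ are bounded in $T$ for $0<q<1$. As $T\to\infty$,
$$
M^1_T\;\sim\;\frac13\,\log\log T\;,
\qquad
M^q_T\;\sim\;\frac{\EE\,\tau^q}{2(q-1)}\,
\left(\frac{\log T}{\sigma}\right)^{2q-2}
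\quad\mbox{for }q>1\;.
$$
For densities of bounded variation, the time average can again be omitted.
\end{theo}

The disorder average cannot be omitted. The growth is caused by rare
configurations, and a typical one behaves as follows.

\begin{theo}
\label{theo-quenched}
Almost surely, $\sup_t\|\,|X|^qe^{-\imath tH}|m\rangle\|<\infty$ for all $q>0$
and $m\in\ZZ$. In particular, $H$ has pure point spectrum.
\end{theo}

Next consider the spin-$\frac12$ chain
$\sum_nt_n(S^x_{n-1}S^x_n+S^y_{n-1}S^y_n)$. After the Jordan-Wigner
transformation, its ground state is the quasi-free state of the spectral
projection $\Pi$ of $H$ onto $(-\infty,0)$. For $m\neq n$ the expectation of
$S^z_mS^z_n$ equals $-|\langle m|\Pi|n\rangle|^2$. The entanglement entropy of a
block $J$ of $L$ consecutive spins is
$$
\Ss_L\;=\;\Tr\,\varphi(\chi_J\,\Pi\,\chi_J)\;,
\qquad
\varphi(\mu)\;=\;-\mu\log\mu-(1-\mu)\log(1-\mu)\;,
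$$
where $\chi_J$ denotes the projection onto the sites in $J$.

\begin{theo}
\label{theo-XX}
For every critical random hopping model,
$$
\lim_{x\to\infty}\;x\sum_{|n|>x}\frac12\sum_{m=0,1}
\EE\,|\langle m+n|\Pi|m\rangle|^2\;=\;\frac1{12}\;,
\qquad
\lim_{L\to\infty}\;\EE\,\left|\,\frac{\Ss_L}{\log L}-\frac{\log2}{3}\,\right|
\;=\;0\;.
$$
\end{theo}

Only odd $n$ contribute to the first sum. The first limit is thus the summed
form of Fisher's $n^{-2}$ law \cite{Fis}, with the amplitude $\frac1{12}$
predicted in \cite{HVLM}. We do not prove this law for individual $n$, and we do
not treat the strips with several channels that are also considered in
\cite{BAK}.

\section{A random walk picture for small energies}
\label{sec-walk}

The estimates of this section hold for each fixed configuration. Multiplying $H$
by a constant only changes the unit of time and affects none of the theorems. We
therefore suppose from now on that $t_n\leq\frac12e^{-4}$, so that
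$\|H\|\leq e^{-4}$. The letters $c,C$ denote positive constants depending only
on the laws of $t_0$ and $t_1$, unless stated otherwise. The trace norm and the
Hilbert-Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$.

\vspace{.2cm}

Let $\ce$ and $\co$ be the projections onto the even and odd sites. As $H$
anticommutes with $\ce-\co$, even functions of $H$ preserve the two sublattices
and odd functions exchange them. For $h\geq4$, let $Q_h$ be the spectral
projection of $H$ onto $[-e^{-h},e^{-h}]$. Define
$$
W_0=0\;,\qquad W_n-W_{n-1}\;=\;(-1)^{n+1}\log t_n\;,
\qquad w_n\;=\;e^{(-1)^nW_n}\;.
$$
Then $t_nw_{n-1}w_n=1$, and hence
\begin{equation}
\label{eq-basic}
H\,w_n|n\rangle\;=\;w_{n+1}^{-1}\,|n+1\rangle\;+\;w_{n-1}^{-1}\,|n-1\rangle\;.
\end{equation}
We write $\osc_JW=\max_JW-\min_JW$.

\begin{lemma}
\label{lem-move}
For even $n$ and $m$,
\begin{equation}
\label{eq-move}
\left\|\,Q_h\left(|n\rangle-(-1)^{\frac{n-m}{2}}e^{W_n-W_m}|m\rangle\right)\right\|
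\;\leq\;|n-m|^{\frac12}\,\max_k\,e^{W_n-W_k-h}\;,
\end{equation}
where $k$ runs between $n$ and $m$. For odd $n$ and $m$ the same holds with $-W$
in place of $W$. For every finite interval $J$,
\begin{equation}
\label{eq-rankone}
\max\left\{\|Q_h\chi_J\ce\|_2^2\,,\,\|Q_h\chi_J\co\|_2^2\right\}
\;\leq\;1+|J|^2\,e^{2(\osc_JW-h)}\;.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Sum \eqref{eq-basic} with alternating signs over the odd sites $k$ between $n$
and $m$, and multiply by $w_n$. This writes the vector in brackets as $H\phi$
with $|\phi_k|=e^{W_n-W_k}$. Now use $\|Q_hH\|\leq e^{-h}$. The odd case is the
same. Fixing $m\in J$ and varying $n\in J$, one sees that $Q_h\chi_J\ce$ is
within Hilbert-Schmidt distance $d=|J|e^{\osc_JW-h}$ of an operator of rank at
most one. Its largest singular value is at most $1$, and the squares of the
others add up to at most $d^2$. The same applies to $Q_h\chi_J\co$.
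\hfill$\Box$

\vspace{.2cm}

A solution of $H\psi=z\psi$ is described by the vectors
$\Psi_n=(t_n\psi_n,\psi_{n-1})$. They satisfy $\Psi_n=\Tt^z(n,m)\Psi_m$, where
$$
\Tt^z(n,m)\;=\;\Tt^z_{n-1}\cdots\Tt^z_m\;=\;\Tt^z(m,n)^{-1}
\quad(n\geq m)\;,
\qquad
\Tt^z_n\;=\;\begin{pmatrix}z\,t_n^{-1}&-t_n\\ t_n^{-1}&0\end{pmatrix}.
$$
Since $\Tt^0_{n+1}\Tt^0_n=-\diag(t_{n+1}/t_n,\,t_n/t_{n+1})$, one has
$\|\Tt^0(n,m)\|\leq Ce^{|W_n-W_m|}$. Suppose that $\|\Tt^0(n,m)\|\leq M$ for all
$n,m$ in an interval $J$. Expanding the product in powers of $z$ then gives
\begin{equation}
\label{eq-perturb}
\|\Tt^z(n,m)-\Tt^0(n,m)\|\;\leq\;M\left((1+CM|z|)^{|J|}-1\right)\;,
\qquad m\leq n\mbox{ in }J\;.
\end{equation}
Call an interval $h$-flat if it has at most $h^2$ sites and $W$ oscillates by at
most $h/4$ on it. Let $Y_h(J)$ be the least number of $h$-flat intervals into
which $J$ can be partitioned.

\begin{lemma}
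\label{lem-flat}
For $h\geq4$, $|z|\leq e^{-h/2}$ and $n,m\in J$,
$$
\|\Tt^z(n,m)\|\;\leq\;e^{C\,h\,Y_h(J)}\;,
\qquad
\|Q_h\chi_J\|_2^2\;\leq\;C\,Y_h(J)\;.
$$
\end{lemma}

\noindent{\bf Proof.}
On an $h$-flat interval \eqref{eq-perturb} applies with $M=Ce^{h/4}$. As
$h^2e^{-h/4}$ is bounded, the transfer matrices there have norm at most
$Ce^{h/4}$. Multiply these bounds, together with the bounded single steps between
the intervals, and recall that $\|A^{-1}\|=\|A\|$ if $\det A=1$. The second
claim follows by adding \eqref{eq-rankone} over the partition.
\hfill$\Box$

\section{Growth of transfer matrices near the band center}
\label{sec-growth}

At energies of size $e^{-h}$, the natural unit of length is $h^2$ and the natural
unit for the logarithm of a solution is $h$. In these units all estimates of this
section are uniform in $h\geq4$.

\begin{lemma}
\label{lem-Y}
There is $c_0>0$ such that $\;\EE\,e^{c_0Y_h(J)}\leq e^{C(1+|J|h^{-2})}$.
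\end{lemma}

\noindent{\bf Proof.}
$Y_h$ is subadditive, and its values on disjoint intervals are independent. It
is therefore enough to prove a uniform exponential tail for $|J|\leq h^2$. We may
take $h$ large, since $Y_h(J)\leq|J|$. Cut $J$ into at most $k$ intervals, each
containing at most $h^2/k$ increments of $W$. The increments are bounded and
independent, and $\EE\,W_n$ is bounded. By Hoeffding's maximal inequality each
piece is $h$-flat with probability at least $1-2e^{-ck}$. Hence
$\PP(Y_h(J)>k)\leq2ke^{-ck}$.
\hfill$\Box$

\vspace{.2cm}

Lemmas~\ref{lem-flat} and \ref{lem-Y} for an interval of $\lfloor h^2\rfloor$
sites give, by invariance under even shifts,
\begin{equation}
\label{eq-dyson}
\EE\,\langle n|Q_h|n\rangle\;\leq\;C\,h^{-2}\;.
\end{equation}
In particular, $0$ is almost surely not an eigenvalue. We turn to lower bounds.

\begin{lemma}
\label{lem-drift}
For $h\geq4$ and $E\in[e^{-2h},e^{-h}]$ there is an integer $k_0\in[h^2,Ch^2]$
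such that all unit vectors $v\in\RR^2$ satisfy
$$
\EE\,\log\|\Tt^E(2k_0,0)\,v\|\;\geq\;c\,h\;.
$$
\end{lemma}

\noindent{\bf Proof.}
Let $v_k=\Tt^E(2k,0)v$, and let $r_k\in\RR\cup\{\infty\}$ be the first component
of $v_k$ divided by the second. Set $\tilde r_k=-1/r_k$. With $a=t_{2k-2}$ and
$b=t_{2k-1}$, one computes
\begin{equation}
\label{eq-riccati}
r_k\;=\;E+\frac{b^2\,r_{k-1}}{a^2-E\,r_{k-1}}\;,
\qquad
\tilde r_k\;=\;\frac{y}{b^2-E\,y}\quad\mbox{with }\;y=E+a^2\,\tilde r_{k-1}\;.
\end{equation}
The variables $\xi_k=\log(b/a)$ are i.i.d., bounded and centered, with variance
$2\sigma^2$. Put $\Sigma_k=\xi_1+\dots+\xi_k$.

\vspace{.1cm}

Suppose first that $h\geq h_0$ with $h_0$ large. One has
$v_k=-\diag(e^{\xi_k},e^{-\xi_k})v_{k-1}+\Oo(E\|v_{k-1}\|)$, and the function
$\xi\mapsto\log\|\diag(e^\xi,e^{-\xi})v\|$ is convex. By Jensen's inequality,
$$
Z_k\;=\;\log\|v_k\|+C\,E\,k
$$
is a submartingale for suitable $C$. We show that it gains an amount of order
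$h$ once the direction of $v_k$ has left the coordinate axes.

\vspace{.1cm}

By \eqref{eq-riccati} there is a constant $C_0$ such that
\begin{eqnarray*}
|r_{k-1}|\leq1&\Longrightarrow&|r_k|\leq C_0\;\mbox{ and }\;
r_k\geq E+e^{2\xi_k}\,r_{k-1}\;,\\
|\tilde r_{k-1}|\leq1&\Longrightarrow&|\tilde r_k|\leq C_0\;\mbox{ and }\;
\tilde r_k\geq E+e^{-2\xi_k}\,\tilde r_{k-1}\;.
\end{eqnarray*}
Let $\theta$ be the first $k$ with $C_0^{-1}\leq|r_k|\leq C_0$. If
$|r_0|,\dots,|r_k|\leq1$, iteration of the first line gives
$$
e^{-2\Sigma_k}\;\geq\;e^{-2\Sigma_k}\,r_k\;\geq\;-1+E\,e^{-2\Sigma_j}\;,
\qquad1\leq j\leq k\;.
$$
This is impossible if $\Sigma_j\leq-2h$ and $\Sigma_k\geq0$. By Donsker's
theorem, such $j<k\leq h^2$ exist with probability at least some $p_0>0$. At the
first time when $|r_k|$ exceeds $1$, it is still at most $C_0$. Hence
$\PP(\theta\leq h^2)\geq p_0$ if $|r_0|\leq1$. If $|r_0|>1$, the same argument
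applies to $\tilde r$ and $-\Sigma$.

\vspace{.1cm}

On the event $\theta\leq h^2$, let $\theta'$ be the first $k\geq\theta$ for which
$|\Sigma_k-\Sigma_\theta|\geq h/10$ or $k=\theta+\lfloor h^2\rfloor$. Between the
sites $2\theta$ and $2\theta'$, the estimate \eqref{eq-perturb} applies with
$M=Ce^{h/5}$, and its right side is at most $Ch^2e^{-3h/5}$. The two components
of $v_\theta$ have comparable size, so
$$
Z_{\theta'}-Z_\theta\;\geq\;|\Sigma_{\theta'}-\Sigma_\theta|-C\;.
$$
By the central limit theorem, the conditional mean of the right side at time
$\theta$ is at least $ch$. On the complementary event replace both stopping
times by $\lfloor h^2\rfloor$. With $k_0=2\lceil h^2\rceil$, optional stopping
gives $\EE\,Z_{k_0}\geq\EE\,Z_{\theta'}\geq\EE\,Z_\theta+p_0ch\geq p_0ch$. Since
$Ek_0\to0$ as $h\to\infty$, this proves the claim for $h\geq h_0$.

\vspace{.1cm}

For $h\leq h_0$ we use Furstenberg's theorem \cite{BL}. It concerns bounded
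i.i.d. matrices in SL$(2,\RR)$ whose support generates an unbounded group leaving
no finite set of directions invariant. It states that
$k^{-1}\EE\log\|v_k\|$ then tends to a positive limit, uniformly in the unit
vector $v$. We may assume that $t_0$ is not constant, since otherwise conjugation
by the non-random matrix $\Tt^E_0$ exchanges the roles of $t_0$ and $t_1$. The
quotient of two matrices $\Tt^E_1\Tt^E_0$ with the same $t_1$ and different $t_0$
is diagonal and hyperbolic. So the group is unbounded, and a finite invariant set
of values of $r$ lies in $\{0,\infty\}$. By \eqref{eq-riccati}, $0$ is sent to
$E\neq0$ and $\infty$ is sent to a finite value, so no such set exists. Thus each
$E>0$ admits $k_0\geq h_0^2$ with $\inf_v\EE\log\|v_{k_0}\|>1$. This inequality
persists for nearby energies, and compactness of $[e^{-2h_0},e^{-4}]$ finishes
the proof.
\hfill$\Box$

\vspace{.2cm}

The next lemma says that with high probability every solution grows on at least
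one side of a given site. For a positive integer $L$ set
$$
A_n(z)\;=\;\sum_\pm\;\Tt^z(n\pm L,n)^{\rm t}\;\Tt^z(n\pm L,n)\;,
$$
where ${\rm t}$ denotes the transpose. This is a polynomial in $z$, and a
positive matrix for real $z$.

\begin{lemma}
\label{lem-fixed}
There is $c_1>0$ with the following property. Let $h\geq4$, $K=L/h^2$ and
$\Lambda=e^{c_1Kh}$. Then for all $n\in\ZZ$ and $E\in[e^{-2h},e^{-h}]$,
$$
\PP\bigl(A_n(E)\geq\Lambda+1\bigr)\;\geq\;1-C\,e^{-cK}\;.
$$
\end{lemma}

\noindent{\bf Proof.}
The variable $V=h^{-1}\log\|\Tt^E(2k_0,0)v\|$ has mean at least $c$. By
Lemmas~\ref{lem-flat} and \ref{lem-Y}, $|V|$ has a uniformly bounded exponential
moment. So $\EE\,e^{-\beta V}\leq1-c\beta+C\beta^2<1$ for a small fixed
$\beta>0$. Iterate this over independent blocks of length $2k_0$, and use the
same two lemmas for the last incomplete block. The result is
$$
\EE\;\|\Tt^E(n\pm L,n)\,v\|^{-\beta/h}\;\leq\;C\,e^{-cK}
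$$
for the upper sign. The lower sign follows by reflection, because
$(\Tt^E_n)^{-1}=U\Tt^E_nU$ with the non-random involution
$U=\left(\begin{smallmatrix}-1&E\\0&1\end{smallmatrix}\right)$.

\vspace{.1cm}

The matrices $\Tt_\pm=\Tt^E(n\pm L,n)$ are independent. Let $v_\pm$ be a unit
vector most contracted by $\Tt_\pm$. For small $c_1$, Markov's inequality shows
that both $\|\Tt_+v_-\|$ and $\|\Tt_-v_+\|$ exceed $\Lambda$ with probability at
least $1-Ce^{-cK}$. For any unit vector $v$,
$$
\|\Tt_\pm\|\,|v\wedge v_\pm|\;\leq\;\|\Tt_\pm v\|\;\leq\;
\|\Tt_\pm\|\,|v\wedge v_\pm|+1\;,
$$
and $|v\wedge v_\pm|\geq\frac12|v_+\wedge v_-|$ for one of the signs. For this
sign $\|\Tt_\pm v\|\geq\frac12(\Lambda-1)$. Hence
$A_n(E)\geq\frac14(\Lambda-1)^2\geq\Lambda+1$ as soon as $\Lambda\geq7$. If
$\Lambda<7$, then $K$ is bounded and the claim holds by enlarging $C$.
\hfill$\Box$

\section{Upper bounds that are uniform in time}
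\label{sec-upper}

For intervals $J,J'$, possibly infinite, define
$$
\Kk(J,J')\;=\;\sup_{|g|\leq1}\|\chi_{J'}\,g(H)\,\chi_J\|_1\;,
\qquad
\Kk_h(J,J')\;=\;\sup_{|g|\leq1}\|\chi_{J'}\,g(H)(1-Q_h)\,\chi_J\|_1\;.
$$
The suprema run over Borel functions. They are measurable, since a countable
family of continuous functions gives the same value. Clearly
\begin{equation}
\label{eq-split}
\Kk(J,J')\;\leq\;\Kk_h(J,J')+\|Q_h\chi_J\|_2\,\|Q_h\chi_{J'}\|_2\;.
\end{equation}
We will often use that $\|A\|_2^2\leq\|A\|_1$ for a contraction $A$.

\begin{proposi}
\label{prop-loc}
Let $h\geq4$, and let $J,J'$ be intervals at distance at least $x\geq h^2$. Then
$$
\EE\,\Kk_h(J,J')\;\leq\;C\,e^{-c\,x/h^2}\;.
$$
\end{proposi}

\noindent{\bf Proof.}
Let $\tilde\Kk_h$ be defined like $\Kk$, but with $g$ supported in
$e^{-2h}\leq|E|\leq e^{-h}$. We claim that for intervals of at most $h^2$ sites
at distance $d$,
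\begin{equation}
\label{eq-shell}
\EE\,\tilde\Kk_h(J,J')\;\leq\;C\,e^{-c\,d/h^2}\;.
\end{equation}
Cutting two arbitrary intervals into such blocks and summing a double geometric
series removes the restriction on the lengths. The proposition then follows from
$\Kk_h\leq\sum_{h'}\tilde\Kk_{h'}$, where $h'$ runs over the powers of $2$ in
$[4,h]$.

\vspace{.1cm}

By Lemma~\ref{lem-flat}, $\tilde\Kk_h(J,J')\leq C(Y_h(J)+Y_h(J'))$. This is
bounded in $L^2(\PP)$ by Lemma~\ref{lem-Y}. Set $L=\lfloor d/2\rfloor$, and
define $K$ and $\Lambda$ as in Lemma~\ref{lem-fixed}. We may assume $K\geq1$. By
the Cauchy-Schwarz inequality, it suffices to show that
$\tilde\Kk_h(J,J')\leq Ce^{-cK}$ outside an event of probability $Ce^{-cK}$.

\vspace{.1cm}

Pick $n\in J$ and $n'\in J'$. The polynomials $A_n$ and $A_{n'}$ are independent.
Let $\Bb_n$ be the closed set of those $E\in[e^{-2h},e^{-h}]$ for which the
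smaller eigenvalue of $A_n(E)$ is at most $\Lambda$. We first prove
\begin{equation}
\label{eq-double}
\PP(\Bb_n\cap\Bb_{n'}\neq\emptyset)\;\leq\;C\,K\,e^{-cK}\;.
\end{equation}
Set $f_n(z)=\det(A_n(z)-\Lambda)$. Lemma~\ref{lem-fixed} gives
$f_n(e^{-h})\geq1$ outside an event of probability $Ce^{-cK}$, and
Lemma~\ref{lem-flat} gives
$$
\log|f_n(z)|\;\leq\;C\,h\,\bigl(K+Y_h([n-L,n+L])\bigr)\;,
\qquad|z|\leq e^{-h/2}\;.
$$
Apply Jensen's formula to the discs about $e^{-h}$ of radii $e^{-h}$ and
$e^{-h/2}-e^{-h}$. The ratio of these radii is at least $e^{h/4}$. On the event
$f_n(e^{-h})\geq1$, the number of zeros of $f_n$ in $[e^{-2h},e^{-h}]$ is
therefore at most $C(K+Y_h([n-L,n+L]))$, a variable of mean at most $CK$. The
same holds for $n'$.

If $\Bb_n\cap\Bb_{n'}$ is not empty, its smallest point is $e^{-2h}$, or a zero
of $f_n$, or a zero of $f_{n'}$. Indeed, at any other point of the intersection
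both defining inequalities are strict, and so they persist to the left. The zeros
of $f_n$ are independent of $\Bb_{n'}$. Given $A_n$, each of them lies in
$\Bb_{n'}$ with probability at most $Ce^{-cK}$, by Lemma~\ref{lem-fixed}. The
same is true with $n$ and $n'$ exchanged, and for the point $e^{-2h}$. This
proves \eqref{eq-double}.

\vspace{.1cm}

Let $\Delta=[e^{-2h},e^{-h}]\setminus\Bb_n$. For $E\in\Delta$ and $k\in J$, every
solution of $H\psi=E\psi$ satisfies
$$
|\psi_k|^2\;\leq\;C\,e^{ChY_h(J)}\,\|\Psi_n\|^2\;\leq\;
C\,e^{ChY_h(J)}\,\Lambda^{-1}\left(\|\Psi_{n+L}\|^2+\|\Psi_{n-L}\|^2\right)\;.
$$
The eigenfunction expansion writes the spectral measure of $|k\rangle$ as the
integral of $|\psi_k|^2$ against a measure on solutions that does not depend on
$k$. These spectral measures are even and have mass one. Integrating, we find
that the spectral projection $\Theta$ onto $\Delta\cup(-\Delta)$ obeys
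$$
\|\Theta\,\chi_J\|_2^2\;\leq\;C\,h^2\,e^{ChY_h(J)}\,\Lambda^{-1}
\;\leq\;C\,h^2\,e^{-\frac12c_1Kh}\;.
$$
The last step holds outside an event of probability $Ce^{-cK}$, by
Lemma~\ref{lem-Y}. The same bound holds for $J'$ and $\Bb_{n'}$. If
$\Bb_n\cap\Bb_{n'}=\emptyset$, split $g$ according to whether $|E|\in\Delta$ or
$|E|\in\Bb_n$. Use the bound at $J$ for the first part and the bound at $J'$ for
the second. Since $\|\chi_J\|_2$ and $\|\chi_{J'}\|_2$ are at most $h$, this
gives $\tilde\Kk_h(J,J')\leq Ch^2e^{-\frac14c_1Kh}\leq Ce^{-cK}$. Thus
\eqref{eq-shell} holds.
\hfill$\Box$

\begin{coro}
\label{coro-tail}
For $|g|\leq1$, $x>0$, $t\geq0$ and every $k\geq0$,
$$
\sum_{|n|>x}p_g(n)\;\leq\;\frac{C}{x}\;,
\qquad
\sum_{|n|>x}p_t(n)\;\leq\;\frac{C_k}{x}\left(\frac{\log^2(2+t)}{x}\right)^k\;.
$$
\end{coro}

\noindent{\bf Proof.}
Let $h\geq4$ and $x\geq2h^2$. For every $n>x$ there are at least $x/8$ sites
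$m\leq0$ of each parity with $m+n\geq x/2$. Apply Proposition~\ref{prop-loc} to
$g(H)(1-Q_h)$ and the half-lines $(-\infty,0]$ and $[x/2,\infty)$, and apply
\eqref{eq-dyson} to $g(H)Q_h$. This gives
$$
\sum_{|n|>x}p_g(n)\;\leq\;\frac Cx\,e^{-cx/h^2}
\;+\;\frac{C}{h^2}\,\sup_{|E|\leq e^{-h}}|g(E)|^2\;.
$$
The choice $h^2=x/2$ proves the first claim, which is trivial for $x<32$. For the
second, let $\lambda=\log(e^4+t)$ and $K=x/\lambda^2$. By the first claim we may
assume $K\geq16$. Take $g(E)=\frac12(e^{-\imath tE}-1)$, so that $p_t(n)=4p_g(n)$
for $n\neq0$, and take $h=\lambda K^{1/4}$. The supremum is then at most
$t^2e^{-2h}\leq e^{-h}$, and the right side is at most $Cx^{-1}e^{-cK^{1/4}}$.
\hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof} of Theorem~\ref{theo-quenched}.
By a shift we may take $m=0$. For large $|n|$ and $h=|n|^{1/3}$,
$$
\sup_t|\langle n|e^{-\imath tH}|0\rangle|\;\leq\;
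\Kk_h(\{0\},\{n\})+\|\,Q_h|0\rangle\|\;.
$$
The first term has mean at most $Ce^{-c|n|^{1/3}}$, so almost surely it decays
faster than any power. For the second, let $l$ maximize $W$ among the even sites
of $[0,\epsilon h]$, where $\epsilon>0$ is so small that $|W|\leq h/2$ there. By
\eqref{eq-move}, $\|Q_h|0\rangle\|\leq e^{-W_l}+Ch^{1/2}e^{-h/2}$. The running
maximum of a non-trivial centered random walk with bounded steps almost surely
exceeds $k^{1/4}$ at all large times $k$ \cite{Hir}. Hence this term also decays
faster than any power of $|n|$. The spectral statement follows from the RAGE
theorem.
\hfill$\Box$

\section{The random singlet limit}
\label{sec-singlet}

Let $B$ be a two-sided standard Brownian motion. For a local maximum $y$ of $B$,
let $[y_-,y_+]$ be the largest interval around $y$ on which $B\leq B(y)$. The
prominence of $y$ is
$$
\min\Bigl\{\,B(y)-\min_{[y_-,y]}B\;,\;B(y)-\min_{[y,y_+]}B\,\Bigr\}\;.
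$$
For a local minimum it is defined using $-B$. By Proposition~\ref{prop-BM} in the
appendix, every value of the prominence that occurs is shared by exactly one
maximum and one minimum. Such a pair is called a singlet. Let $I$ and $I'$ be
bounded real intervals at positive distance, with $I$ to the left of $I'$. A
singlet joins them if it has one point in each. For $0<u_*\leq\infty$, the number
of joining singlets of prominence less than $u_*$ is denoted by
$\Nn_{u_*}(I,I')$. The appendix also shows that
\begin{equation}
\label{eq-intensity}
\EE\,\Nn_{u_*}(I,I')\;=\;\int\nu_{u_*}(dy)\;|I\cap(I'-y)|\;,
\qquad
\nu_{u_*}(dy)\;=\;\int_0^{u_*}\frac{du}{u^3}\;\PP(u^2\tau\in dy)\;.
\end{equation}
Carrying out the integral over $u$ gives
\begin{equation}
\label{eq-nutail}
\nu_{u_*}\bigl((y,\infty)\bigr)\;=\;
\frac12\,\EE\left(\frac{\tau}{y}-\frac1{u_*^2}\right)_+\;,
\qquad
\nu_\infty(dy)\;=\;\frac{dy}{6\,y^2}\;.
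\end{equation}

Fix a sequence of lengths $N\to\infty$, and write $s=\sigma\sqrt N$ and
$\hc_I=\chi_{NI}$. By the theorems of Donsker and Skorokhod, we can realize $B$
and one copy of $H$ for each $N$ on a common probability space, in such a way
that almost surely
\begin{equation}
\label{eq-donsker}
s^{-1}\,W_{\lfloor Ny\rfloor}\;\longrightarrow\;B(y)
\qquad\mbox{locally uniformly in }y\;.
\end{equation}
All limits in this section refer to this coupling. The first step locates the
states of small energy.

\begin{lemma}
\label{lem-diagonal}
Almost surely the following holds. Let $I$ be a bounded interval whose endpoints
are not local extrema of $B$, and suppose that $u>0$ is not the prominence of a
point of $I$. Then $\|Q_{us}\,\hc_I\,\ce\|_2^2$ converges to the number of maxima
in $I$ of prominence greater than $u$. The same holds for $\co$ and the minima.
\end{lemma}

\noindent{\bf Proof.}
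We treat the even sites. For the odd ones, replace $W$ and $B$ by their
negatives. By compactness, it is enough to consider small neighborhoods of each
point $y$ in the closure of $I$.

Suppose that $y$ is not a maximum of prominence at least $u$. Then there is $y'$
with $B(y')>B(y)$ such that $B>B(y)-u$ between $y$ and $y'$. Apply
\eqref{eq-move} with $m$ an even site nearest to $Ny'$. By \eqref{eq-donsker}
there is $\delta>0$ such that $\|Q_{us}|n\rangle\|\leq Ne^{-\delta s}$ for large
$N$ and all even $n$ with $|n/N-y|<\delta$. This neighborhood contributes nothing
in the limit.

Now let $y$ be a maximum of prominence greater than $u$, and let $I_0$ be an open
interval around $y$ on which $B$ oscillates by less than $u/2$. By
\eqref{eq-rankone}, $\|Q_{us}\hc_{I_0}\ce\|_2^2\leq1+o(1)$. For the reverse
inequality choose $y'<y<y''$ such that $B(y')$ and $B(y'')$ are less than
$B(y)-u$, and $y$ is the only maximizer of $B$ on $[y',y'']$. Let
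$\phi=\sum(-1)^{n/2}w_n|n\rangle$, the sum running over the even
$n\in[Ny',Ny'']$. By \eqref{eq-basic}, $H\phi$ consists of two terms of size
$e^{W_k}$, at the odd sites $k$ next to the ends. Hence
$$
\|(1-Q_{us})\phi\|\;\leq\;e^{us}\,\|H\phi\|\;=\;o(\|\phi\|)\;,
\qquad
\|(1-\hc_{I_0})\phi\|\;=\;o(\|\phi\|)\;.
$$
So the operator norm of $Q_{us}\hc_{I_0}\ce$ tends to $1$.
\hfill$\Box$

\vspace{.2cm}

Write $g^{\rm o}(E)=\frac12(g(E)-g(-E))$ for the odd part of $g$. For each $N$,
let $\Av$ be a non-random average over a family of Borel functions with
$|g|\leq1$. We say that these averages are of type $(\kappa,u_*)$, where
$0<u_*\leq\infty$, if
$$
\Av\,|g^{\rm o}(e^{-us})|^2\;\longrightarrow\;
\left\{\begin{array}{ll}\kappa&\;0<u<u_*\;,\\0&\;u>u_*\;,\end{array}\right.
$$
locally uniformly in $u\neq u_*$. For example, the single function $\sgn$ is of
type $(1,\infty)$.

\begin{proposi}
\label{prop-singlet}
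Let $I,I'$ be as in {\rm\eqref{eq-intensity}} and let $\Av$ be of type
$(\kappa,u_*)$. Then, in $L^1(\PP)$,
$$
\Av\,\|\hc_{I'}\,g(H)\,\hc_I\|_2^2\;\longrightarrow\;\kappa\,\Nn_{u_*}(I,I')\;,
\qquad
\|\hc_{I'}\sgn(H)\,\hc_I\|_1\;\longrightarrow\;\Nn_\infty(I,I')\;.
$$
\end{proposi}

\noindent{\bf Proof.}
In this proof the constants may depend on $I$ and $I'$. For small $\epsilon>0$,
Proposition~\ref{prop-loc} shows that $Z'=\Kk_{\epsilon s}(NI,NI')$ has mean at
most $Ce^{-c/\epsilon^2}$ for large $N$. Both sequences in the statement are
bounded by $\Kk(NI,NI')$. By \eqref{eq-split} and Lemmas~\ref{lem-flat} and
\ref{lem-Y}, this is at most $Z'$ plus a sequence that is bounded in $L^2(\PP)$
for fixed $\epsilon$. The sequences are thus uniformly integrable, and it remains
to prove convergence in probability.

\vspace{.1cm}

Take $R$ large, with $I,I'\subset[-R/2,R/2]$, and put $I_R=[-R,R]$. Let $Z''$ be
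the sum of $\Kk_{R^{1/4}s}(NI,J')$ over the two half-lines $J'$ outside $NI_R$.
By Proposition~\ref{prop-loc}, $\EE\,Z''\leq Ce^{-c\sqrt R}$. The number
$\Nn_\infty=\Nn_\infty(I,I')$ is finite by \eqref{eq-intensity}. We work on the
event that all joining singlets have prominence in $(\epsilon,R^{1/4})$. Its
probability tends to $1$ as $\epsilon\to0$ and $R\to\infty$.

\vspace{.1cm}

The extrema in $I_R$ have finitely many prominences $u_1,\dots,u_m$ above
$\epsilon$, and each $u_j$ belongs to exactly one singlet. Almost surely none of
$\epsilon$, $u_*$, $R^{1/4}$ is a prominence. Choose $\delta>0$, depending on
$B$, such that the intervals $[u_j-\delta,u_j+\delta]$ are disjoint and avoid
these three numbers. Define the projections
$$
\Theta_j\;=\;Q_{(u_j-\delta)s}-Q_{(u_j+\delta)s}\;.
$$
By Lemma~\ref{lem-diagonal},
$\|(Q_{\epsilon s}-\sum_j\Theta_j)\hc_{I_R}\|_2\to0$. The same lemma describes
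the diagonal of $\Theta_j$ inside $NI_R$. In the limit it has unit mass on the
even sites at the maximum of the $j$th singlet, and unit mass on the odd sites at
its minimum, as far as these points lie in $I_R$. It has no other mass.

\vspace{.1cm}

Set $G_j=\hc_{I'}\,g(H)\,\Theta_j\,\hc_I$. Then
$\|G_j\|_1\leq\|\Theta_j\hc_{I'}\|_2\|\Theta_j\hc_I\|_2$. This tends to $1$ if
the $j$th singlet joins $I$ and $I'$, and to $0$ otherwise. Uniformly in $g$, we
obtain
\begin{equation}
\label{eq-decomp}
\Bigl\|\,\hc_{I'}\,g(H)\,\hc_I-\sum_{j\;{\rm joining}}G_j\,\Bigr\|_1\;\leq\;Z'+o(1)\;,
\qquad
\Kk(NI,NI')\;\leq\;\Nn_\infty+Z'+o(1)\;.
\end{equation}

Let $\approx$ denote equality up to $o(1)$ in Hilbert-Schmidt norm, uniformly in
$g$. The joining singlets have distinct points in $I$. If $I_j\subset I$ are
disjoint neighborhoods of these points, then $G_j\approx G_j\hc_{I_j}$. So the
$G_j$ are asymptotically orthogonal in the Hilbert-Schmidt sense. Consider one of
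them, and suppose that the maximum of the singlet lies in $I$. The other case is
symmetric. Then $\Theta_j\hc_I\approx\Theta_j\ce\hc_I$ and
$\hc_{I'}\Theta_j\approx\hc_{I_R}\co\Theta_j$. Moreover $\Theta_j$ commutes with
$\ce$, and $\co\,g(H)\,\ce=g^{\rm o}(H)\,\ce$. Therefore
$$
G_j\;\approx\;\hc_{I_R}\,\co\,g(H)\,\Theta_j\,\ce\,\hc_I
\;\approx\;\hc_{I_R}\,g^{\rm o}(H)\,\Theta_j\,\hc_I\;.
$$
Removing the factor $\hc_{I_R}$ changes the squared Hilbert-Schmidt norm by at
most $Z''$, because $u_j+\delta<R^{1/4}$. Finally,
$$
\Av\,\|g^{\rm o}(H)\,\Theta_j\,\hc_I\|_2^2\;=\;
\Tr\left(\hc_I\,\Theta_j\,(\Av|g^{\rm o}|^2)(H)\right)
$$
tends to $\kappa$ if $u_j<u_*$ and to $0$ otherwise. For contractions one has
$|\,\|A\|_2^2-\|A'\|_2^2|\leq2\|A-A'\|_1$. Together with \eqref{eq-decomp} this
gives
$$
\Bigl|\,\Av\,\|\hc_{I'}\,g(H)\,\hc_I\|_2^2-\kappa\,\Nn_{u_*}(I,I')\,\Bigr|
\;\leq\;2\,Z'+\Nn_\infty\,Z''+o(1)\;.
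$$
Letting $N\to\infty$, and then $\epsilon\to0$ and $R\to\infty$, proves the first
claim. For the second, the upper bound is in \eqref{eq-decomp}. The lower bound
follows from the first claim for $g=\sgn$ and from $\|A\|_2^2\leq\|A\|_1$.
\hfill$\Box$

\begin{coro}
\label{coro-limit}
If $\Av$ is of type $(\kappa,u_*)$, then
$\;N\sum_{|n|>N}\Av\,p_g(n)\to2\,\kappa\,F(u_*^{-2})$.
\end{coro}

\noindent{\bf Proof.}
Let $\mu_N=N\sum_{n>0}\Av\,p_g(n)\,\delta_{n/N}$. By Corollary~\ref{coro-tail},
$\mu_N((y,\infty))\leq C/y$. The number of $m\in NI$ of a given parity with
$m+n\in NI'$ is $\frac N2|I\cap(I'-\frac nN)|+\Oo(1)$. Both this number and its
main term vanish unless $n\geq N\,{\rm dist}(I,I')$. Hence
$$
\EE\,\Av\,\|\hc_{I'}\,g(H)\,\hc_I\|_2^2\;=\;
\int\mu_N(dy)\;|I\cap(I'-y)|\;+\;\Oo(N^{-1})\;.
$$
By Proposition~\ref{prop-singlet} and \eqref{eq-intensity}, this tends to the
same integral against $\kappa\,\nu_{u_*}$. For $|I|=|I'|$ the integrands are all
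the tent functions with support in $(0,\infty)$. Thus
$\mu_N\to\kappa\,\nu_{u_*}$ vaguely on $(0,\infty)$. The limit has no atoms and
no mass escapes to infinity, so
$\mu_N((1,\infty))\to\kappa\,\nu_{u_*}((1,\infty))$. Now use \eqref{eq-nutail}
and the evenness of $p_g$.
\hfill$\Box$

\section{Proof of the asymptotic laws}
\label{sec-proofs}

Averaging the second bound of Corollary~\ref{coro-tail} over time gives, for
$T\geq2$ and every $k$,
\begin{equation}
\label{eq-dominate}
x\,P_T(x)\;\leq\;C_k\,\min\left\{1\,,\,(\ell_T/x)^k\right\}\;.
\end{equation}
This bound also holds without the time average.

\vspace{.2cm}

\noindent{\bf Proof} of Theorem~\ref{theo-profile}.
It suffices to consider sequences $x=N\to\infty$ and $T=T_N\geq2$ along which
$(\ell_T/N)^{1/2}=s^{-1}\log T$ has a limit $u_*\in[0,\infty]$. If $u_*=0$, both
$NP_T(N)$ and $F(N/\ell_T)$ tend to zero, the former by \eqref{eq-dominate}. So
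let $u_*>0$. For $g(E)=e^{-\imath tE}$ one has $|g^{\rm o}(E)|^2=\sin^2(tE)$, and
$$
\int_0^\infty\frac{2\,dt}{T}\;e^{-\frac{2t}{T}}\,\sin^2(tE)
\;=\;\frac12\;\frac{T^2E^2}{1+T^2E^2}\;.
$$
The time average is therefore of type $(\frac12,u_*)$. By
Corollary~\ref{coro-limit}, $NP_T(N)\to F(u_*^{-2})$, which is the first claim.

\vspace{.1cm}

Now suppose that the densities have bounded variation. Again only $u_*>0$
matters. Then $\lambda=\log T$ tends to infinity and $N=\Oo(\lambda^2)$. The
uniform average over the short window $t\in[T,T+T\lambda^{-8}]$ is still of type
$(\frac12,u_*)$, since both its length and its position are $T^{1+o(1)}$. It is
thus enough to show that
\begin{equation}
\label{eq-slow}
\|p_t-p_T\|_{\ell^1}\;\leq\;C\,\lambda^{-4}
\qquad\mbox{for all $t$ in this window.}
\end{equation}
Let $L=\lceil\lambda^4\rceil$. Apply Proposition~\ref{prop-loc} with $h=3\lambda$
to $e^{-\imath tH}-1$. For $|n|\geq L$, $m=0,1$ and $0\leq t\leq2T$ this yields
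$$
\EE\,|\langle n|e^{-\imath tH}|m\rangle|\;\leq\;
C\,e^{-c\lambda^2}+2\,T\,e^{-3\lambda}\;\leq\;C\,T^{-2}\;.
$$
By Duhamel's formula, restricting $H$ to $[-L,L]$ therefore changes $p_t$ by at
most $C/T$ in $\ell^1$, for all $t\leq2T$. For the restricted operator, passing
from time $T$ to time $t$ is the same as multiplying its $2L$ hopping terms by
$t/T$. This changes the law of each of them by at most $C\lambda^{-8}$ in total
variation, and their joint law by at most $CL\lambda^{-8}$. Hence
\eqref{eq-slow} holds.
\hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof} of Theorem~\ref{theo-moments}.
The argument is the same with and without time average. One has
$M^q_T=q\int_0^\infty dx\,x^{q-1}P_T(x)$. For $q<1$ this is bounded, by
$P_T\leq1$ and \eqref{eq-dominate}. For $q>1$, substitute $x=y\,\ell_T$. By
Theorem~\ref{theo-profile}, \eqref{eq-dominate} and dominated convergence,
$$
\frac{M^q_T}{\ell_T^{\,q-1}}\;\longrightarrow\;q\int_0^\infty dy\;y^{q-2}\,F(y)
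\;=\;\frac{\EE\,\tau^q}{2(q-1)}\;.
$$
For $q=1$, the ranges $x<1$ and $x>\ell_T$ contribute $\Oo(1)$. As
$|F(y)-\frac16|\leq\frac y2$, Theorem~\ref{theo-profile} shows that the remaining
range contributes $(\frac16+o(1))\log\ell_T$. This is asymptotic to
$\frac13\log\log T$.
\hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof} of Theorem~\ref{theo-XX}.
Almost surely $\Pi=\frac12(1-\sgn(H))$. Corollary~\ref{coro-limit} for $g=\sgn$
shows that the first limit equals $\frac14\cdot2F(0)=\frac1{12}$.

\vspace{.1cm}

Let $G=(1-\chi_J)\sgn(H)\chi_J$. On $\ell^2(J)$ the eigenvalues of $G^*G$ are
$4\mu(1-\mu)$, where $\mu$ runs over those of $\chi_J\Pi\chi_J$. The elementary
inequalities $4\mu(1-\mu)\leq\varphi(\mu)/\log2\leq(4\mu(1-\mu))^{1/2}$, see
\cite{Top}, give
\begin{equation}
\label{eq-entropy}
\|G\|_2^2\;\leq\;\frac{\Ss_L}{\log2}\;\leq\;\|G\|_1\;.
\end{equation}
Write $G=G_++G_-$ according to the two half-lines outside $J$. Then
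$\|G\|_2^2=\sum_\pm\|G_\pm\|_2^2$ and $\|G\|_1\leq\sum_\pm\|G_\pm\|_1$. We show
that each of these four terms, divided by $\log L$, tends to $\frac16$ in
$L^1(\PP)$. By shift and reflection it is enough to treat
$G_+=\chi_{(0,\infty)}\sgn(H)\chi_{(-L,0]}$.

\vspace{.1cm}

For $j\geq0$ consider the two pairs of intervals
$$
\bigl(\,(-2^{j+1},-2^j]\,,\,(0,2^{j+1}]\,\bigr)\;,
\qquad
\bigl(\,(-2^j,0]\,,\,(2^j,2^{j+1}]\,\bigr)\;.
$$
Together with $((-1,0],(0,1])$, the corresponding rectangles tile
$(-\infty,0]\times(0,\infty)$. Let $a_j$ be the sum of the squared
Hilbert-Schmidt norms of the two corresponding blocks of $\sgn(H)$, and let $b_j$
be the sum of their trace norms. If $2^m\leq L<2^{m+1}$, then
\begin{equation}
\label{eq-dyadic}
\sum_{j<m}a_j\;\leq\;\|G_+\|_2^2\;\leq\;\|G_+\|_1\;\leq\;
1+\sum_{j\leq m}b_j+\sum_{j>m}\Kk\bigl((-L,0],(2^j,2^{j+1}]\bigr)\;.
\end{equation}
In the last sum use \eqref{eq-split} with $h^2=2^{j-(j-m)/4}$. By
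Proposition~\ref{prop-loc} and \eqref{eq-dyson}, the $j$th term has mean at most
$C\,2^{-(j-m)/4}$. So this sum has bounded mean.

\vspace{.1cm}

Let $n_j$ be the number of singlets of $B$ that join one of the two pairs with
index $j$. Brownian scaling is an ergodic transformation, so the sequence $(n_j)$
is stationary and ergodic. By \eqref{eq-intensity} and \eqref{eq-nutail},
$$
\EE\,n_0\;=\;2\int_1^2dy\int_0^y\frac{dy'}{6\,(y+y')^2}\;=\;\frac{\log2}{6}\;.
$$
Fix $k$. Proposition~\ref{prop-singlet} with $N=2^j$ shows that
$$
\lim_{j\to\infty}\;\EE\,\Bigl|\,\frac1k\sum_{i<k}a_{j+i}-\frac{\log2}6\,\Bigr|
\;=\;\EE\,\Bigl|\,\frac1k\sum_{i<k}n_i-\frac{\log2}6\,\Bigr|\;,
$$
and likewise for $b_j$. By the ergodic theorem the right side tends to $0$ as
$k\to\infty$. Grouping the indices into blocks of length $k$, we conclude that
the Ces\`aro means of $(a_j)$ and of $(b_j)$ tend to $\frac16\log2$ in
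$L^1(\PP)$. Since $m\log2\sim\log L$, the claim follows from \eqref{eq-dyadic}
and \eqref{eq-entropy}.
\hfill$\Box$

\section*{Appendix: the singlets of a Brownian path}

Formula \eqref{eq-intensity} is Fisher's fixed point distribution \cite{Fis,LMF}.
We derive it from the following theorem of Neveu and Pitman \cite{NP}. The
extrema of $B$ of prominence at least $u$ are called $u$-extrema. They are
alternately maxima and minima, and they form a stationary renewal process of
intensity $u^{-2}$. The piece of path between two consecutive ones is a
$u$-slope. It attains its maximum and minimum at its ends. The height $u+\zeta$
and the length $l$ of a typical $u$-slope satisfy
\begin{equation}
\label{eq-NP}
\EE\left(e^{-\frac12k^2l}\;;\;\zeta\in d\zeta\right)\;=\;
\frac{k}{\sinh(uk)}\;e^{-\zeta\,k\coth(uk)}\;d\zeta\;,\qquad\zeta\geq0\;.
\end{equation}

\begin{proposi}
\label{prop-BM}
Almost surely, every value of the prominence that occurs is shared by exactly one
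maximum and one minimum of $B$. A given $u>0$ is almost surely not such a value,
and {\rm\eqref{eq-intensity}} holds.
\end{proposi}

\noindent{\bf Proof.}
Consider the extreme values of $B$ on finitely many disjoint compact intervals,
one value for each interval. Their successive differences have a joint density,
because of the independent Gaussian increments between the intervals. Using
rational intervals, one sees that almost surely all local extrema have distinct
values, and that distinct pairs of a maximum and a minimum have distinct
differences of values.

Let $y$ have prominence $u$. The two adjacent $u$-slopes have heights at least
$u$. They cannot both exceed $u$, since the prominence would then be larger. So
exactly one of them has height $u$. Conversely, let a $u$-slope have height $u$.
Its two neighbors are strictly higher, and hence both of its ends have prominence
exactly $u$. There is at most one such slope for each $u$, which proves the first
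claim. The set of prominences is countable, so almost every $u$ belongs to it
with probability zero. By scaling this holds for every $u$.

Take a grid $0<u_0<\dots<u_m<\infty$. Count, for all $j<m$, the $u_j$-slopes of
height less than $u_{j+1}$ that join $I$ and $I'$. Only finitely many
$u_0$-extrema are involved, and the heights in question are distinct. For a
sufficiently fine grid, depending on $B$, the counted slopes are therefore
exactly the joining singlets with prominence in $[u_0,u_m)$. The count is at most
the square of the number of $u_0$-extrema in $I\cup I'$, which is integrable for
a renewal process. Its mean is
$$
\sum_{j<m}\;\frac1{u_j^2}\;
\EE\left(\,|I\cap(I'-l)|\;;\;\zeta<u_{j+1}-u_j\right)\;,
$$
where $(\zeta,l)$ has the law \eqref{eq-NP} with $u=u_j$. At $\zeta=0$ the
density in \eqref{eq-NP} equals $u^{-1}\,\EE\,e^{-\frac12k^2u^2\tau}$. As the mesh
tends to zero, the sum thus converges to
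$\int_{u_0}^{u_m}du\,u^{-3}\,\EE\,|I\cap(I'-u^2\tau)|$. Letting $u_0\downarrow0$
and $u_m\uparrow u_*$ gives \eqref{eq-intensity}.
\hfill$\Box$

\end{document}
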